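# Bisimilarity of context-free processes is EXPTIME-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bisimilarity of Basic Process Algebra (BPA, or context-free processes) was known to be EXPTIME-hard and decidable in doubly exponential time. We close this gap with a deterministic single-exponential algorithm. The algorithm also handles probabilistic BPA, which combine nondeterministic and probabilistic branching. We further show that non-bisimilar processes are distinguished at single-exponential depth, and that deciding whether a process is bisimilar to some finite-state process is EXPTIME-complete. The main ingredient is a counting theorem: all failures of left cancellation, at all finite approximations of bisimilarity, occur near only exponentially many processes.

## 1. Introduction

A BPA is a context-free grammar in Greibach normal form, read as a transition system. Equivalently, it is a pushdown automaton with one control state and no silent moves.

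### Previous results

Baeten, Bergstra and Klop [1] proved bisimilarity decidable for *normed* BPA, in which every symbol can terminate. Hirshfeld, Jerrum and Moller [10] put that case in polynomial time.

For arbitrary BPA, Christensen, Hüttel and Stirling [6] proved decidability. Burkart, Caucal and Steffen [3] gave an elementary algorithm in 1995, and Jančar [11] gave an explicit proof of the 2-EXPTIME bound that they had indicated. Srba [16] proved PSPACE-hardness. Kiefer [14] proved EXPTIME-hardness and posed the problem of closing the gap. A single-exponential algorithm is known for deterministic BPA [15].

Forejt, Jančar, Kiefer and Worrell [7, 8] studied bisimilarity of probabilistic pushdown automata and three subclasses. They proved PSPACE-completeness for one-counter automata and EXPTIME-completeness for visibly pushdown automata. Their reduction, together with [12, 17], makes the general problem Ackermann-complete. The remaining class is probabilistic BPA (pBPA). It was shown decidable in [2], and placed in 3-EXPTIME in [7] and in 2-EXPTIME in [8].

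A process is *regular* if it reaches finitely many bisimilarity classes, that is, if it is bisimilar to a finite-state process. Regularity of BPA was known to be PSPACE-hard [16] and in 2-EXPTIME [4, 9].

### New results

Let Δ be a pBPA with $n$ stack symbols and right-hand sides of length at most two. Let α and β be configurations, and let $\sim_k$ denote $k$-step bisimilarity.

**Theorem A.** Whether $\alpha\sim\beta$ can be decided in deterministic time
$$2^{O(n^2\log n)}\cdot \mathrm{poly}(|\Delta|+|\alpha|+|\beta|).$$
Hence bisimilarity is EXPTIME-complete for BPA, for fully probabilistic BPA, and for pBPA.

**Theorem B.** If $\alpha\not\sim\beta$, then $\alpha\not\sim_k\beta$ for some
$$k\le 2^n\max(|\alpha|,|\beta|)+2^{O(n^2\log n)}.$$

**Theorem C.** A regular configuration α reaches at most $(|\alpha|+1)\,2^{O(n^2\log n)}$ bisimilarity classes. Regularity is EXPTIME-complete for BPA and for pBPA.

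The hardness in Theorem A is Kiefer's theorem that bisimilarity is EXPTIME-hard both for BPA and for fully probabilistic BPA [14]. Our upper-bound proofs are self-contained.

### Outline

Unnormed processes are difficult because they do not admit cancellation: $As\sim At$ does not imply $s\sim t$. Earlier work [3, 6, 11] describes exceptional tails by words of exponential length, which leaves doubly exponentially many candidates.

We show that exponentially many tails suffice (Section 3). The number of exceptions to cancellation is *subadditive* under concatenation. Moreover, each exception for a symbol solves a contracting system of equations, whose solutions are controlled by the exceptions for symbols of smaller norm.

The exceptional tails form a finite *core*, away from which processes decompose as in the normed case (Section 4). This gives Theorem B (Section 5). We then compute the core and the relations $\sim_k$ together, by induction on $k$ (Section 6). Section 7 treats regularity.

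We use several established ideas: Caucal's self-bisimulations [5], the pairs $(A\gamma,B)$ from the normed theory [10], and the use of ultimately periodic words and equivalence levels in [11].

## 2. Preliminaries

### The model

A pBPA has a finite set $V$ of symbols and finitely many rules $A\xrightarrow{a}d$. Here $a$ is an action and $d$ is a rational probability distribution on words of length at most two. The rule gives the word $A\sigma$ an $a$-transition to the image of $d$ under $\tau\mapsto\tau\sigma$. The empty word has no transitions.

A BPA is a pBPA whose distributions are all Dirac. A pBPA is *fully probabilistic* if it has at most one rule for each symbol and action.

The length restriction is harmless. Given longer right-hand sides, introduce a symbol $[\sigma]$ for each single symbol σ and each nonempty suffix σ of a right-hand side. Give $[A\sigma]$ the rules of $A$, with each outcome τ replaced by $[\tau][\sigma]$, where $[\varepsilon]=\varepsilon$. This takes polynomial time, and erasing brackets preserves behaviour.

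We assume that $n=|V|\ge2$ and that $V$ contains a symbol ⊥ with no rules. We write $x\to y$, and call this a *step*, if $y$ is in the support of a transition of $x$. The set of such $y$ is $\mathrm{Succ}(x)$.

For an equivalence $E$, define the equivalence $\Phi(E)$ as follows. We have $x\,\Phi(E)\,y$ if each transition of either state is matched by a transition of the other that has the same action and gives the same mass to every $E$-class.

Let $\sim_k$ be the total relation for integers $k\le0$, and let ${\sim_{k+1}}=\Phi(\sim_k)$ for $k\ge0$. These equivalences decrease. By finite branching, their intersection is bisimilarity $\sim$, the largest equivalence $E$ with $E\subseteq\Phi(E)$. Put
$$e(x,y)=\sup\{k:x\sim_k y\}\in\mathbb N\cup\{\infty\}.$$
For a nonempty finite set $F$, put $e(x,F)=\max_{f\in F}e(x,f)$, and write $x\sim_kF$ for $e(x,F)\ge k$.

### Norms

The *norm* $\|\alpha\|\in\mathbb N\cup\{\infty\}$ is the least number of steps from α to ε. It is additive under concatenation, and norms of symbols are computable in polynomial time. A word is *normed* if its norm is finite. Let $U$ be the set of unnormed symbols; it contains ⊥.

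A step that rewrites the first symbol $A$ to τ is *reducing* if $A$ is normed and $\|\tau\|=\|A\|-1$. Otherwise it is *non-reducing*, and then $\|\tau\|\ge\|A\|$. Every normed symbol has a reducing step, and such a step produces only symbols of smaller norm.

List the normed symbols as $A_1,A_2,\dots$ by nondecreasing norm. By induction, $\|A_i\|<2^i$, and every word reached from $A_i$ by reducing steps has length at most $i$.

We use the following conventions throughout.

- $M=2^n$, so every normed symbol has norm less than $M$.
- A word is *short* if it has length at most $n+2$. There are at most $S=(n+1)^{n+2}$ short words.
- A quantity is *moderate* if it is at most $2^{O(n^2\log n)}$, with an absolute implied constant.
- For symbols with $\|A\|\le\|B\|<\infty$, we fix a word $\gamma=\gamma_{AB}$ reached from $B$ by $\|A\|$ reducing steps. Then $\|A\gamma\|=\|B\|$. The words $A\gamma$ and $B$, and all their successors, are short.

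### States

Anything after an unnormed symbol is inaccessible. Let $X$ consist of the infinite words over $V\setminus U$ and the finite words in $(V\setminus U)^*U$. Its elements are called *states*.

For $\alpha\in V^*$ and $x\in X$, the state $\alpha x$ is the concatenation, cut after its first unnormed symbol if there is one. The state $\delta^\omega$, for $\delta\ne\varepsilon$, is cut in the same way. If α is unnormed, then $\alpha x$ does not depend on $x$. Every state can be written $As$ with $s\in X$; we take $s=\bot$ when $A\in U$.

For nonempty α, the transitions of $\alpha x$ are the images of those of α under $\tau\mapsto\tau x$. A configuration α behaves exactly as the state $\alpha\bot$. From now on, Greek letters $\alpha,\beta,\gamma,\dots$ denote finite words, and $\sim_k$ is a relation on $X$.

Let $\mathrm{cl}(F)$ be the closure of $F\subseteq X$ under reducing steps. The set $\mathrm{cl}(\{x\})$ contains all nonempty suffixes of $x$, and each of its elements is a short word followed by such a suffix. So if $x$ has $m$ distinct nonempty suffixes, then $|\mathrm{cl}(\{x\})|\le mS$.

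### Four elementary facts

**(F1) Contraction.** $e(\alpha x,\alpha y)\ge\|\alpha\|+e(x,y)$.

Indeed, one proves $\alpha x\sim_j\alpha y$ for $j\le\|\alpha\|+e(x,y)$ by induction on $j$. For nonempty α, match each rule with itself; a step lowers the norm by at most one.

It follows that states with the same first $k$ letters are $\sim_k$-equivalent. It also follows that $x\sim_k\delta x$ with $\delta\ne\varepsilon$ implies $x\sim_k\delta^\omega$.

**(F2) Matching.** If $x\sim_k y$, $k\ge1$ and $x\to x'$, then there is a step $y\to y'$ with $x'\sim_{k-1}y'$. We call it a *response*.

This holds because the class of $x'$ has positive mass in the matching distribution.

**(F3) Descent.** Suppose that λ is normed, $\|\lambda\|\le\|\mu\|$ and $\lambda x\sim_j\mu y$. Then $x\sim_{j-\|\lambda\|}\delta y$ for some δ with $\|\delta\|\ge\|\mu\|-\|\lambda\|$ and $|\delta|\le|\mu|+\|\lambda\|$.

If $j\le\|\lambda\|$, take $\delta=\mu$. Otherwise, follow a reducing path from λ to ε and take responses.

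**(F4) Locality.** Let α, β be nonempty, let $u,v\in X$, and let $E,E'$ be equivalences. Suppose that $\lambda u\,E\,\mu u$ implies $\lambda v\,E'\,\mu v$ for all $\lambda,\mu\in\mathrm{Succ}(\alpha)\cup\mathrm{Succ}(\beta)$. Then $\alpha u\,\Phi(E)\,\beta u$ implies $\alpha v\,\Phi(E')\,\beta v$.

Indeed, two distributions that agree on a partition of the successor words also agree on every coarser partition.

## 3. Counting the exceptions

A *ball* is a pair $(x,k)\in X\times\mathbb Z$. A nonempty finite set $F\subseteq X$ *covers* a set $P$ of balls if $x\sim_kF$ for all $(x,k)\in P$. We call $P$ a *chain* if $x\sim_{\min(k,l)}y$ for all $(x,k),(y,l)\in P$.

**Lemma 1.** Every chain is covered by one state.

*Proof.* Assume that the chain is nonempty. If its levels are bounded, take the centre of a ball of greatest level. Otherwise take balls $(x_i,k_i)$ in the chain with $k_i\to\infty$. By König's lemma we may assume that $x_i$ converges letter by letter to some $f\in X$. For any $(x,k)$ in the chain and all large $i$, we have $x\sim_kx_i\sim_kf$. ∎

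A *cancellation set* for a normed word α is a nonempty finite set $H\subseteq X$ such that, for all $s,t,k$,
$$\alpha s\sim_{k+\|\alpha\|}\alpha t\quad\Longrightarrow\quad s\sim_kt\ \text{ or }\ s\sim_kH.$$
Let $h(\alpha)$ be the least size of such a set, or ∞ if there is none. Note that $h(\varepsilon)=1$.

**Lemma 2.**

(a) Let $H$ be a cancellation set for α, and let $F$ be nonempty and finite. There is $F'\supseteq H$ with $|F'|\le|F|+|H|$ such that $\alpha s\sim_{k+\|\alpha\|}F$ implies $s\sim_kF'$.

(b) For normed α and β, $h(\alpha\beta)\le h(\alpha)+h(\beta)$.

*Proof.* (a) For $f\in F$, consider the balls $(s,k)$ with $\alpha s\sim_{k+\|\alpha\|}f$ and $s\not\sim_kH$. If $(s,k)$ and $(t,l)$ are two of them and $k\le l$, then $\alpha s\sim_{k+\|\alpha\|}\alpha t$, and hence $s\sim_kt$. So these balls form a chain. Add one covering state to $H$ for each $f$.

(b) Let $H_\alpha,H_\beta$ be least cancellation sets. Apply (a) to the word β, with $H=H_\beta$ and $F=H_\alpha$. Suppose that $\alpha\beta s\sim_{k+\|\alpha\beta\|}\alpha\beta t$. Then $\beta s\sim_{k+\|\beta\|}\beta t$ or $\beta s\sim_{k+\|\beta\|}H_\alpha$. In either case, $s\sim_kt$ or $s\sim_kF'$. ∎

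**Definition.** A *system* is a quadruple $(\alpha,\alpha',\beta,\beta')$ of short words such that α and β are normed and
$$\|\alpha'\|\ge\|\alpha\|,\qquad \|\beta'\|>\|\beta\|.$$
For $j\ge0$, a *$j$-solution* is a pair of states $(s,u)$ with
$$\alpha s\sim_j\beta'u,\qquad \beta u\sim_j\alpha's. \tag{1}$$

There are at most $S^4$ systems. The strict inequality makes (1) a contraction wherever α and β can be cancelled. The next lemma uses this to obtain a bound that is *linear* in $h(\alpha)$ and $h(\beta)$.

**Lemma 3.** Fix a system with $h(\alpha),h(\beta)<\infty$. The balls $(s,j-\|\alpha\|)$, taken over all $j$ and all $j$-solutions $(s,u)$, are covered by at most $3(h(\alpha)+h(\beta))$ states.

*Proof.* By Lemma 2(a), it suffices to cover the balls $(\alpha s,j)$ by $2(h(\alpha)+h(\beta))$ states. Take least cancellation sets $H_\alpha,H_\beta$. For a $j$-solution $(s,u)$, put
$$m=\max\{\|\alpha\|+e(s,H_\alpha),\ \|\beta\|+e(u,H_\beta)\}.$$
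Choose an element of the disjoint union $H_\alpha\sqcup H_\beta$ that attains this maximum, preferring $H_\beta$ in case of a tie. Call it the *anchor* of the solution.

Suppose first that $m\ge j$. If the anchor $p$ is in $H_\alpha$, then $\alpha s\sim_j\alpha p$. If it is in $H_\beta$, then $\alpha s\sim_j\beta'u\sim_j\beta'p$. So $\alpha H_\alpha\cup\beta'H_\beta$ covers all these balls.

We claim that the balls $(\alpha s,j)$ with $m<j$ and a fixed anchor form a chain. Lemma 1 then finishes the proof.

Take a $j$-solution $(s,u)$ and a $\tilde\jmath$-solution $(\tilde s,\tilde u)$ of this kind, with values $m\le\tilde m$. Put $J=\min(j,\tilde\jmath)$, so that $m<J$. For $m<i\le J$ we have
$$u\sim_{i-1-\|\beta\|}\tilde u\quad\Longrightarrow\quad s\sim_{i-\|\alpha\|}\tilde s, \tag{2}$$
$$s\sim_{i-\|\alpha\|}\tilde s\quad\Longrightarrow\quad u\sim_{i-\|\beta\|}\tilde u. \tag{3}$$

For (2), contraction and (1) give $\alpha s\sim_i\beta'u\sim_i\beta'\tilde u\sim_i\alpha\tilde s$. We can cancel α because $e(s,H_\alpha)<i-\|\alpha\|$. For (3), they give $\beta u\sim_i\alpha's\sim_i\alpha'\tilde s\sim_i\beta\tilde u$. We can cancel β because $e(u,H_\beta)<i-\|\beta\|$.

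If the common anchor is in $H_\beta$, then $u\sim_{m-\|\beta\|}\tilde u$. If it is in $H_\alpha$, then $s\sim_{m-\|\alpha\|}\tilde s$. In that case the tie-breaking rule gives $e(u,H_\beta)<m-\|\beta\|$. So (3) also holds for $i=m$, and again $u\sim_{m-\|\beta\|}\tilde u$.

Now apply (2) and (3) alternately for $i=m+1,\dots,J$. This gives $s\sim_{J-\|\alpha\|}\tilde s$, and hence $\alpha s\sim_J\alpha\tilde s$. ∎

**Lemma 4.** Every normed symbol $A$ satisfies $h(A)\le(6nS^4)^n$. In particular, $h(A)$ is moderate.

*Proof.* Put $q=6nS^4$. We prove $h(A_i)\le q^i$ by induction on $i$. Let $A=A_i$, and suppose that
$$As\sim_{k+\|A\|}At\quad\text{but}\quad s\not\sim_kt.$$
Then $k\ge1$. We must cover all such balls $(s,k)$.

Follow a reducing path of length $\|A\|$ from $As$ to $s$, and take responses from $At$. If all responses were reducing, they would end in $t$ and give $s\sim_kt$. So there is a first non-reducing response. Just before it we have
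$$\sigma s\sim_{k+\|\sigma\|}\sigma't,$$
where σ and σ′ are nonempty words of equal norm, both reached from $A$ by reducing steps.

Let $\sigma\to\alpha$ be the reducing step and $\sigma'\to\beta'$ its non-reducing response. Also choose a reducing step $\sigma'\to\beta$, and let $\sigma\to\alpha'$ be a response to it. Then $(\alpha,\alpha',\beta,\beta')$ is a system, and $(s,t)$ is a $(k+\|\alpha\|)$-solution.

The words α and β have length at most $n$ and norm less than $\|A\|$, so they use only earlier symbols. By induction and Lemma 2(b), $h(\alpha),h(\beta)\le nq^{i-1}$. By Lemma 3, the balls $(s,k)$ arising from one system are covered by $6nq^{i-1}$ states. The union over all these systems is a cancellation set of size at most $q^i$. (If there are no balls to cover, any singleton will do.) ∎

Call a state *$j$-special* if it equals $\alpha s$ or $\beta u$ for some $j$-solution $(s,u)$ of some system.

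**Proposition 5.** There is a set $G$ of moderately many states, each with moderately many distinct suffixes, such that $z\sim_jG$ for all $j$ and all $j$-special $z$.

*Proof.* By Lemmas 2–4, each system has a moderate cover $F$ as in Lemma 3. Its $j$-solutions satisfy $\alpha s\sim_j\alpha F$ and $\beta u\sim_j\alpha's\sim_j\alpha'F$. Let $G_0$ be the union of the sets $\alpha F\cup\alpha'F$ over all systems. It has moderate size and the required covering property. It remains to bound the number of suffixes.

Call $\sigma\delta^\omega$ a *lasso* if σ is short and $1\le|\delta|\le4(n+2)M$. There are finitely many lassos, and each has moderately many suffixes. We show that every $j$-special state is $\sim_j$-equivalent to a lasso. Let $(s,u)$ satisfy (1).

*Case $\|\alpha\|\le\|\beta\|$.* Descent in the first equation gives $s\sim_{j-\|\alpha\|}\eta u$ with $\|\eta\|>\|\beta\|-\|\alpha\|$. The second equation then gives $\beta u\sim_j\alpha'\eta u$, where $\|\alpha'\eta\|>\|\beta\|$. A second descent gives $u\sim_{j-\|\beta\|}\delta u$ with $\delta\neq\varepsilon$. Hence $\alpha s\sim_j\beta'\delta^\omega$ and $\beta u\sim_j\beta\delta^\omega$.

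*Case $\|\alpha\|>\|\beta\|$.* Descent in the second equation gives $u\sim_{j-\|\beta\|}\eta s$ with $\|\eta\|\ge\|\alpha\|-\|\beta\|$. Then $\alpha s\sim_j\beta'\eta s$, where $\|\beta'\eta\|>\|\alpha\|$. A second descent gives $s\sim_{j-\|\alpha\|}\delta s$ with $\delta\ne\varepsilon$. Hence $\alpha s\sim_j\alpha\delta^\omega$ and $\beta u\sim_j\alpha'\delta^\omega$.

In both cases (F3) gives $|\delta|\le2(n+2)+2(n+2)M\le4(n+2)M$.

Obtain $G$ by replacing each $f\in G_0$ with a lasso $f'$ that maximises $e(f,f')$. If $z$ is $j$-special and $z\sim_jf$, then some lasso is $\sim_j$-equivalent to $f$. Therefore $z\sim_jf\sim_jf'$. ∎

## 4. Cores

For $L\in\{1,2,\dots,\infty\}$, an *$L$-core* is a finite set $C\subseteq X$ such that

- $U\subseteq C=\mathrm{cl}(C)$, and
- $z\sim_jC$ whenever $j<L$ and $z$ is $j$-special.

By Proposition 5, $\mathrm{cl}(U\cup G)$ is an ∞-core of moderate size. Every finite superset of an $L$-core that is closed under reducing steps is again an $L$-core.

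**Lemma 6.** Let $C$ be an $L$-core and $k\le L$ an integer.

(a) If λ and μ are short, $\|\lambda\|<\|\mu\|$ and $\lambda u\sim_{k-1}\mu u$, then $\lambda u\sim_{k-1}C$.

(b) Suppose that $x\sim_ky$, that $x\to x'$ is reducing, that $y\to y'$ is non-reducing, and that $x'\sim_{k-1}y'$. Then $x'\sim_{k-1}C$, and $y''\sim_{k-1}C$ for every reducing step $y\to y''$.

(c) If σ is normed and $\sigma s\sim_kC$, then $s\sim_{k-\|\sigma\|}C$.

(d) Suppose that $As\sim_kBu$ with $\|A\|\le\|B\|<\infty$, and let $\gamma=\gamma_{AB}$. Then at least one of the following holds:

- *the split case:* $s\sim_{k-\|A\|}\gamma u$, and consequently $A\gamma u\sim_kBu$;
- *the core case:* $s\sim_{k-\|A\|}C$ and $u\sim_{k-\|B\|}C$.

*Proof.* All statements are trivial for $k\le0$, so let $k\ge1$.

(a) The pair $(u,u)$ is a $(k-1)$-solution of the system $(\lambda,\lambda,\lambda,\mu)$.

(b) Write $x=As$, $y=Bu$, $x'=\alpha s$ and $y'=\beta'u$, where α and β′ are the outcomes used in the two steps.

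If $B$ is unnormed, then so is β′. Thus $y'=\beta's$ and (a) applies. In this case there is no $y''$.

If $B$ is normed, take any reducing step $y\to y''=\beta u$ and a response $x\to\alpha's$. Then $(s,u)$ is a $(k-1)$-solution of the system $(\alpha,\alpha',\beta,\beta')$. So $x'$ and $y''$ are $(k-1)$-special.

(c) Suppose that $x\sim_kc\in C$ and that $x\to x'$ is reducing. Take a response $c\to c'$. If it is reducing, then $c'\in C$. Otherwise (b) applies. In both cases $x'\sim_{k-1}C$. Iterate this along a reducing path from σ to ε.

(d) Suppose that $s\not\sim_{k-\|A\|}\gamma u$, so that $k>\|A\|$. Follow the $\|A\|$ reducing steps from $Bu$ to $\gamma u$, and take responses from $As$. They cannot all be reducing, since they would then end in $s$.

Let the $i$-th response be the first non-reducing one. By (b), there are words σ and σ′, of norms $\|A\|-i$ and $\|B\|-i$, with $\sigma s\sim_{k-i}C$ and $\sigma'u\sim_{k-i}C$. Now (c) gives the core case. ∎

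## 5. Proof of Theorem B

Fix an ∞-core $C$ of moderate size. Lemma 6(c) says that, for normed σ,
$$e(\sigma s,C)\le\|\sigma\|+e(s,C). \tag{4}$$

Let $X_0=\{\sigma c:\sigma\in V^*,\ c\in C\}$. Since $U\subseteq C$, every $x\in X_0$ has such a presentation with σ normed. The least norm of such a σ is the *height* $\mathrm{ht}(x)$.

The set $X_0$ is closed under steps. Since $C=\mathrm{cl}(C)$, a reducing step $x\to x'$ satisfies $\mathrm{ht}(x')\le\max(\mathrm{ht}(x)-1,0)$.

Put
$$b=(n+3)M,\qquad T=(n^2+2)b,\qquad W=\{\sigma c:\sigma\text{ short},\ c\in C\}.$$
The set $W$ has moderate size. Its elements and their successors have height less than $b$.

### Two gaps

By the pigeonhole principle, there is an integer $\ell$ with $0\le\ell\le|W|^2T$ such that no value $e(x,y)$ with $x,y\in W$ lies in $(\ell,\ell+T]$. Call a pair $(x,y)\in W^2$ *close* if $e(x,y)>\ell$. A close pair therefore has $e(x,y)>\ell+T$.

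Put $\theta(w)=\max(\ell,e(w,C))$. For symbols with $\|A\|\le\|B\|<\infty$, define the *excess* of $(A,B)$ as
$$\sup\{\,e(A\gamma w,Bw)-\theta(w)\ :\ w\in X,\ \theta(w)<\infty\,\},$$
where $\sup\emptyset=-\infty$. There are at most $n^2$ excesses. So there is $g\in\{b,2b,\dots,(n^2+1)b\}$ such that none lies in $(g,g+b]$. Call $(A,B)$ *good* if its excess is greater than $g$, and hence greater than $g+b$. Note that $g\ge M$ and $g+b\le T$.

Let $R$ be the least equivalence on $X$ that is closed under prefixing by words and contains

- all close pairs, and
- all pairs $(A\gamma v,Bv)$ with $(A,B)$ good and $v\in X$.

We show that $R$ relates all states of $X_0$ that agree to sufficient depth, and that $R$ is a bisimulation.

Call $x$ *absorbed* if some $c\in C$ satisfies both $x\,R\,c$ and $e(x,c)>\ell$. We will use the following observation.

> (†) If $s$ and $u$ are absorbed, λ and μ are short, and $e(\lambda s,\mu u)>\ell$, then $\lambda s\,R\,\mu u$.

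Indeed, replacing $s$ and $u$ by their elements of $C$ yields a close pair.

**Claim 1.** If $x\in X_0$ and $e(x,C)>\ell+\mathrm{ht}(x)$, then $x$ is absorbed.

*Proof.* We show by induction on $|\sigma|$ that $x=\sigma c_0$ is absorbed whenever σ is normed, $c_0\in C$ and $e(x,C)>\ell+\|\sigma\|$. This is trivial for $\sigma=\varepsilon$.

Let $\sigma=A\sigma'$. By (4) and induction, $\sigma'c_0$ is absorbed, say by $c'$. Choose $c\in C$ with $e(x,c)>\ell$. Then $(Ac',c)$ is close, so $x\,R\,Ac'\,R\,c$. ∎

**Claim 2.** If $x,y\in X_0$ have heights at most $m$, and $x\sim_ky$ with $k>\ell+g+m$, then $x\,R\,y$.

*Proof.* We use induction on $m$. If $m=0$, the pair is close. Otherwise write $x=As$ and $y=Bu$, with $\|A\|\le\|B\|$ by symmetry.

If $B$ is unnormed, then $y\in C$. So $x$ is absorbed by Claim 1, and (†) applies.

Let $B$ be normed. The states $s$ and $\gamma u$ have heights at most $m'=\max(m-\|A\|,0)$, and $\mathrm{ht}(u)\le\max(m-\|B\|,0)$. Apply Lemma 6(d).

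In the core case, Claim 1 and $g\ge M$ show that $s$ and $u$ are absorbed. So (†) applies.

In the split case we have $s\,R\,\gamma u$. This follows by induction if $m'>0$, and because the pair is close if $m'=0$. It remains to prove $A\gamma u\,R\,Bu$, knowing that $A\gamma u\sim_kBu$. If $u$ is absorbed, use (†). Otherwise Claim 1 gives $\theta(u)\le\ell+m<k-g$, so $(A,B)$ is good. ∎

**Claim 3.** Suppose that $\theta(w)<\infty$, that $\|\lambda\|=\|\mu\|<\infty$, and that $\lambda w\sim_k\mu w$ with $k>\theta(w)+g+\|\lambda\|$. Then $\lambda v\,R\,\mu v$ for every $v\in X$.

*Proof.* We use induction on $\|\lambda\|$, the case $0$ being trivial. Write $\lambda=A\lambda'$ and $\mu=B\mu'$, with $\|A\|\le\|B\|$ by symmetry, and apply Lemma 6(d).

The core case and (4) would give $e(w,C)\ge k-\|\mu\|>\theta(w)$, which is impossible. So
$$\lambda'w\sim_{k-\|A\|}\gamma\mu'w\qquad\text{and}\qquad A\gamma\mu'w\sim_kB\mu'w.$$
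The first relation gives $\lambda'v\,R\,\gamma\mu'v$ by induction. The second shows that $(A,B)$ is good, because (4) gives $\theta(\mu'w)\le\theta(w)+\|\mu'\|<k-g$. Hence $\lambda v\,R\,A\gamma\mu'v\,R\,\mu v$. ∎

**Claim 4.** $R\subseteq\Phi(R)$, and hence $R\subseteq{\sim}$.

*Proof.* If $x\,R\,y$, then $Ax\,\Phi(R)\,Ay$, by matching each rule with itself. So $R\cap\Phi(R)$ is an equivalence closed under prefixing. It therefore suffices to show that the generators of $R$ lie in $\Phi(R)$.

Let $(x,y)$ be close, so that $x\,\Phi(\sim_{\ell+T})\,y$. All states in $\mathrm{Succ}(x)\cup\mathrm{Succ}(y)$ have height less than $b$. By Claim 2, any two of them that are $\sim_{\ell+T}$-equivalent are $R$-related. Thus $x\,\Phi(R)\,y$.

Now let $(A,B)$ be good and $v\in X$. There is $w$ with $\theta(w)<\infty$ and $A\gamma w\sim_{k+1}Bw$, where $k=\theta(w)+g+b$. By locality (F4), it suffices to prove that
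$$\lambda w\sim_k\mu w\ \Longrightarrow\ \lambda v\,R\,\mu v$$
for all short λ and μ. Assume the left side.

- If $\|\lambda\|<\|\mu\|$, then Lemma 6(a,c) gives $e(w,C)\ge k-\|\lambda\|>\theta(w)$. This is impossible, and so is the symmetric case.
- If the norms are equal and finite, Claim 3 applies.
- If both norms are infinite, then $\lambda w=\lambda v=\lambda\bot\in W$, and likewise for μ. Claim 2 applies. ∎

The states $\alpha\bot$ and $\beta\bot$ have heights at most $M\max(|\alpha|,|\beta|)$. By Claims 2 and 4, they are bisimilar whenever they are $\sim_k$-equivalent for
$$k=\ell+g+M\max(|\alpha|,|\beta|)+1.$$
Since $\ell+g$ is moderate, this proves Theorem B. All the bounds used are explicit functions of $n$. ∎

## 6. Proof of Theorem A

We must decide $\sim_L$ for exponentially large $L$. We first show how to do this given an $L$-core, and then how to compute one.

### Deciding $\sim_L$ from an $L$-core

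Let $C$ be an $L$-core with $L$ finite. For $1\le k\le L$, define the *type*
$$\mathrm{tp}_k(u)=\{(c,i):c\in C,\ 0\le i<k,\ u\sim_ic\}.$$
A type is determined by any one of its members with greatest $i$. So there are at most $k|C|$ types. If $\mathrm{tp}_k(u)=\mathrm{tp}_k(v)$, then
$$u\sim_iC\ \text{ and }\ i<k\quad\Longrightarrow\quad u\sim_iv. \tag{5}$$

**Lemma 7.** Suppose that $\mathrm{tp}_k(u)=\mathrm{tp}_k(v)$. If $j\le k$, $\|\alpha\|=\|\beta\|$ and $\alpha u\sim_j\beta u$, then $\alpha v\sim_j\beta v$.

*Proof.* We use induction on $j$, for all α and β simultaneously. The statement is trivial if $j\le0$, or if the common norm is $0$ or ∞. Otherwise write $\alpha=A\alpha_1$ and $\beta=B\beta_1$, with $\|A\|\le\|B\|$ by symmetry, and apply Lemma 6(d).

In the core case, Lemma 6(c) gives $u\sim_{j-\|\beta\|}C$. By (5), $u\sim_{j-\|\beta\|}v$. Thus $\alpha v\sim_j\alpha u\sim_j\beta u\sim_j\beta v$.

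In the split case,
$$\alpha_1u\sim_{j-\|A\|}\gamma\beta_1u\qquad\text{and}\qquad A\gamma\beta_1u\sim_jB\beta_1u.$$
By induction, the first relation also holds with $v$ in place of $u$. So $\alpha v\sim_jA\gamma\beta_1v$, and it remains to transfer the second relation. By locality, it suffices to prove that
$$\lambda\beta_1u\sim_{j-1}\mu\beta_1u\ \Longrightarrow\ \lambda\beta_1v\sim_{j-1}\mu\beta_1v$$
for all short λ and μ.

For equal norms this is the induction hypothesis. If, say, $\|\lambda\|<\|\mu\|$, then Lemma 6(a,c) and (5) give $u\sim_{j-1-\|\lambda\beta_1\|}v$. By contraction,
$$\lambda\beta_1v\sim_{j-1}\lambda\beta_1u\sim_{j-1}\mu\beta_1u\sim_{j-1}\mu\beta_1v.\qquad∎$$

Order a pair of states as $(As,Bu)$ with $\|A\|\le\|B\|$. Its *$k$-key* is
$$\big(k,\ A,\ B,\ \mathrm{tp}_k(s),\ \mathrm{tp}_k(u),\ r\big),$$
where the bit $r$ is $1$ exactly when $B$ is normed and $s\sim_{k-\|A\|}\gamma_{AB}u$. Over all $k\le L$ there are at most $2n^2L^3|C|^2$ keys.

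**Lemma 8.** The $k$-key of a pair determines whether the pair is $\sim_k$-equivalent.

*Proof.* Suppose that $As\sim_kBu$ and that $(A\tilde s,B\tilde u)$ has the same key. We show that $A\tilde s\sim_kB\tilde u$. If both symbols are unnormed, the two pairs are identical.

If only $B$ is unnormed, then $Bu=B\tilde u\in C$. Lemma 6(c) and (5) give $s\sim_{k-\|A\|}\tilde s$, so $A\tilde s\sim_kAs$.

If both symbols are normed and $r=0$, then the core case of Lemma 6(d) holds. By (5) and contraction, $As\sim_kA\tilde s$ and $Bu\sim_kB\tilde u$.

If $r=1$, then $A\gamma u\sim_kBu$. Lemma 7 gives $A\gamma\tilde u\sim_kB\tilde u$. The second pair also has $r=1$, so $A\tilde s\sim_kA\gamma\tilde u$. ∎

To *truncate* a state at $k$, keep its first $k$ letters and append ⊥, leaving states of length at most $k$ unchanged. This preserves the $\sim_k$-class.

**Lemma 9.** Suppose that we are given an $L$-core $C$ consisting of finite words, two finite states $x,y$, and $0\le k\le L$. Then $x\sim_ky$ can be decided in time polynomial in $|\Delta|$, $S$, $L$, $|x|+|y|$ and the total length of the words in $C$.

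*Proof.* We use a recursive procedure with a global table, initially empty, that maps keys to truth values.

**Test**$(x,y,k)$:

1. If $k=0$, return true. Otherwise truncate $x$ and $y$ at $k$, and compute $Y=C\cup\mathrm{cl}(\{x,y\})$.
2. For $j=1,\dots,k$, compute $\sim_j$ on $Y$ by treating each pair $(x',y')\in Y^2$ as follows.
   - Compute its $j$-key. If the key is in the table, use the stored value.
   - Otherwise call **Test** at level $j-1$ on all pairs from $\mathrm{Succ}(x')\cup\mathrm{Succ}(y')$. Decide $x'\sim_jy'$ from the definition of Φ, and store the answer under the key.
3. Return whether $x\sim_ky$.

The set $Y$ is closed under reducing steps and contains $C$. So the states $s$, $u$ and $\gamma u$ needed for a $j$-key lie in $Y$. The key can therefore be read off from the relations $\sim_i$ on $Y$ with $i<j$, which are already known. Lemma 8 shows that the procedure is correct.

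While a $j$-key is being evaluated, only keys of lower level are encountered. Hence each key is evaluated at most once in the whole computation. An evaluation makes $O(n^4)$ direct recursive calls and compares polynomially many sums of the input probabilities.

The total number of calls is thus $O(n^6L^3|C|^2)$. In each call, $|Y|\le|C|+2(L+1)S$, and the work outside recursive calls is polynomial in the stated parameters. ∎

### Computing cores

For an $L$-core $C$, put
$$C^+=\mathrm{cl}(\{\sigma c:\sigma\text{ short},\ c\in C\}).$$
Then $C\subseteq C^+\subseteq C^{++}$, and all three sets are $L$-cores.

**Lemma 10.** Let $C$ be an $L$-core with $L$ finite. For every $L$-solution $(s,u)$ of a system, the same system has an $L$-solution $(s_0,u_0)\in(C^{++})^2$ with $\alpha s\sim_L\alpha s_0$ and $\beta u\sim_L\beta u_0$.

*Proof.* The state $\beta u$ is $(L-1)$-special, so $\beta u\sim_{L-1}C$. By Lemma 6(c), $u\sim_{L-1-\|\beta\|}c$ for some $c\in C$. Since $\|\beta'\|>\|\beta\|$, we gain a level:
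$$\alpha s\sim_L\beta'u\sim_L\beta'c\in C^+.$$
Lemma 6(c) for $C^+$ gives $s\sim_{L-\|\alpha\|}s_0$ for some $s_0\in C^+$. Then
$$\beta u\sim_L\alpha's\sim_L\alpha's_0\in C^{++}.$$
Lemma 6(c) for $C^{++}$ gives $u\sim_{L-\|\beta\|}u_0$ for some $u_0\in C^{++}$. By contraction, replacing $(s,u)$ by $(s_0,u_0)$ preserves the $\sim_L$-classes of all four terms in (1). ∎

The set $C_1=U$ is a $1$-core. Given an $L$-core $C_L$ of finite words, construct $C_{L+1}$ as follows.

1. Using Lemma 9, find all $L$-solutions in $(C_L^{++})^2$ of all systems. Collect the resulting $L$-special states.
2. Using Lemma 9 again, keep one collected state from each $\sim_L$-class, and truncate it at $L$.
3. Let $C_{L+1}$ be the union of $C_L$ and the closure of the kept states.

By Lemma 10, $C_{L+1}$ is an $(L+1)$-core.

By Proposition 5, the $L$-special states meet at most $|G|$ classes of $\sim_L$. So step 2 keeps at most $|G|$ states, although the algorithm does not know $G$. It follows that
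$$|C_L|\le n+L(L+1)S|G|,$$
and that all words in $C_L$ have length $O(L+n)$. Thus $C_L$ is computed in time polynomial in $|\Delta|$, $L$, $S$ and $|G|$.

To decide $\alpha\sim\beta$, let $L$ be the bound of Theorem B, compute $C_L$, and test $\alpha\bot\sim_L\beta\bot$ by Lemma 9. Since $S$ and $|G|$ are moderate, the running time is as stated in Theorem A. ∎

## 7. Proof of Theorem C

### Upper bound

Let $C$ and $X_0$ be as in Section 5. Since $C$ is finite, $e(t,C)=\infty$ means that $t$ is bisimilar to an element of $C$.

**Lemma 11.** Let $t\in X_0$, and let δ be nonempty and normed. If the states $\delta^mt$, for $m\ge0$, lie in finitely many bisimilarity classes, then $e(t,C)=\infty$.

*Proof.* There are a state $t'=\delta^mt$ and a nonempty power η of δ with $t'\sim\eta t'$. Hence $t'\sim\eta^it'$ for all $i$. Write $t'=\sigma c$ with σ normed and $c\in C$, and choose $i$ with $\|\eta^i\|\ge\|\sigma\|$.

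Follow $\|\sigma\|$ reducing steps from $\sigma c$ to $c$, and take bisimilar responses from $\eta^it'$. If all responses are reducing, they end in a state $\zeta t'\sim c$ with ζ normed. Otherwise, apply Lemma 6(b), for every $k$, at the first non-reducing response. This again gives a normed ζ with $e(\zeta t',C)=\infty$. In both cases (4) gives $e(t,C)=\infty$. ∎

We combine this with the usual stack-pumping argument; compare [9]. Let α be regular. By induction on the length of a path, every nonempty word reachable from α has the form
$$A_pB_p\cdots B_1\alpha',$$
where $p\ge0$, α′ is a suffix of α, and there are symbols $A_0,\dots,A_p$ with
$$\alpha\to^*A_0\alpha'\qquad\text{and}\qquad A_{i-1}\to^*A_iB_i\quad(1\le i\le p).$$
(These $A_i$ are unrelated to the ordering by norm used earlier.)

If $p\le n$, the corresponding state is a short word followed by $\alpha'\bot$.

If $p>n$, there are indices $p-n\le i<j\le p$ with $A_i=A_j$. Put
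$$\zeta=A_pB_p\cdots B_{j+1},\qquad\delta=B_j\cdots B_{i+1},\qquad t=B_i\cdots B_1\alpha'\bot.$$
The state is $\zeta\delta t$, and $\zeta\delta$ is short. If $\zeta\delta$ is unnormed, the state equals $\zeta\delta\bot$. Otherwise $A_i\to^*A_i\delta$ and $A_i\to^*\zeta\to^*\varepsilon$, so every $\delta^mt$ is reachable. By Lemma 11, the state is then bisimilar to $\zeta\delta c$ for some $c\in C$.

Thus α reaches at most $S(|C|+|\alpha|+1)$ classes, which is the bound claimed.

To decide regularity, explore the reachable classes breadth first. Keep one representative of each class, and compare configurations using Theorem A. Accept if the search finishes, and reject if the number of classes exceeds the bound. A step increases length by at most one, so all representatives have at most exponential length. The running time in Theorem A is polynomial in these lengths, so the search takes exponential time.

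### Lower bound

A *hit-or-run game* [14] consists of:

- a finite set of vertices, each owned by Player 0 or Player 1, including an initial vertex $\mathit{in}$;
- an additional final vertex $\mathit{fin}$ and a target $\kappa\in\mathbb N$;
- finitely many edges $(q,k,r)$ with $k\in\mathbb N$, at least one leaving each nonfinal vertex and none leaving $\mathit{fin}$.

Play starts at $(\mathit{in},0)$. At $(q,m)$, the owner of $q$ chooses an edge $(q,k,r)$ and play moves to $(r,m+k)$. Player 1 wins exactly when play reaches $(\mathit{fin},m)$ with $m\ne\kappa$. Kiefer [14, Proposition 3.1] proved that determining the winner is EXPTIME-complete when numbers are written in binary.

We adapt his reduction to bisimilarity. The new ingredient is a counter that *saturates* up to bisimilarity, so that both resulting processes are regular. The construction uses no probabilities. Its long right-hand sides can be removed as in Section 2.

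**The counter.** Take symbols $P_0,P_1,\dots$, one for each bit position of the numbers in the game. Give $P_i$ the value $2^i$. For a word $w$ over these symbols, let $\mathrm{val}(w)$ be the sum of the values. Let $\langle k\rangle$ be the word given by the binary expansion of $k$. The rules are
$$P_i\xrightarrow{\mathsf a}P_0\cdots P_{i-1},\qquad P_i\xrightarrow{\mathsf a}P_i,\qquad P_i\xrightarrow{\mathsf a}\langle\kappa\rangle\bot.$$

Consider the finite system on $\{0,\dots,\kappa+1\}$ in which $0$ is dead and each $i\ge1$ has the $\mathsf a$-successors $i-1$, $i$ and κ. Directly from the rules, the graph of the map
$$w\bot\mapsto\min(\mathrm{val}(w),\kappa+1)$$
is a bisimulation. State $i$ of the finite system has distance exactly $i$ from the dead state, so its states are pairwise non-bisimilar. Therefore the states $w\bot$ form finitely many classes, and $w\bot\sim\langle\kappa\rangle\bot$ holds exactly when $\mathrm{val}(w)=\kappa$.

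**The game.** Add symbols $Y_q$ and $Y'_q$ for every vertex $q$. Use each edge $t=(q,k,r)$ as an action, and put $\pi_t=Y_r\langle k\rangle$ and $\pi'_t=Y'_r\langle k\rangle$. Add the following rules, where $t$ and $t'$ range over the edges leaving $q$.

- For the final vertex: $Y_{\mathit{fin}}\xrightarrow{\mathsf b}\varepsilon$ and $Y'_{\mathit{fin}}\xrightarrow{\mathsf b}\langle\kappa\rangle\bot$.
- For a vertex $q$ of Player 1: $Y_q\xrightarrow{t}\pi_t$ and $Y'_q\xrightarrow{t}\pi'_t$.
- For a vertex $q$ of Player 0, use Defender's forcing [13], with new symbols $Z_q$ and $Z_t$:
$$Y_q\xrightarrow{\mathsf b}Z_q,\qquad Y_q\xrightarrow{\mathsf b}Z_t,\qquad Y'_q\xrightarrow{\mathsf b}Z_t,$$
$$Z_q\xrightarrow{t}\pi_t,\qquad Z_t\xrightarrow{t}\pi'_t,\qquad Z_t\xrightarrow{t'}\pi_{t'}\quad(t'\ne t).$$

Call $(q,w)$ *balanced* if $Y_qw\bot\sim Y'_qw\bot$. The rules show that $(\mathit{fin},w)$ is balanced exactly when $\mathrm{val}(w)=\kappa$. At a vertex of Player 1, $(q,w)$ is balanced exactly when $(r,\langle k\rangle w)$ is balanced for every edge $(q,k,r)$. At a vertex of Player 0, the same holds with "some" in place of "every".

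So if $(q,w)$ is balanced, Player 0 wins from $(q,\mathrm{val}(w))$ by preserving balance. For the converse, take the union of $\sim$ with

- the pairs $(Y_qw\bot,Y'_qw\bot)$ for which Player 0 wins from $(q,\mathrm{val}(w))$, and
- the pairs $(Z_qw\bot,Z_tw\bot)$ for which $t$ leads from $(q,\mathrm{val}(w))$ to a position won by Player 0.

This relation is a bisimulation in the ordinary sense. Consequently $x=Y_{\mathit{in}}\bot$ and $y=Y'_{\mathit{in}}\bot$ are bisimilar exactly when Player 0 wins the game.

Every state reachable from $x$ or $y$ is a counter state $w\bot$ preceded by at most one symbol. So $x$ and $y$ are regular.

**From bisimilarity to regularity.** The last step follows Srba's method [16]. Add symbols $I,J$ and fresh actions $\mathsf c,\mathsf d$, with rules
$$I\xrightarrow{\mathsf c}IJ,\qquad I\xrightarrow{\mathsf c}\varepsilon,\qquad J\xrightarrow{\mathsf d}\varepsilon,\qquad J\xrightarrow{\mathsf d}J,\qquad J\xrightarrow{\mathsf d}Y'_{\mathit{in}}\bot.$$
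The state $Ix$ reaches exactly the states $IJ^mx$, the states $J^mx$, and the states reachable from $x$ or $y$.

If $x\sim y$, then ${\sim}\cup\{(J^mx,J^{m'}x):m,m'\ge1\}$ is a bisimulation. So all $J^mx$ with $m\ge1$ are bisimilar, and by (F1) so are all $IJ^mx$ with $m\ge1$. Hence $Ix$ is regular.

If $x\not\sim y$, then the shortest $\mathsf d$-path from $J^mx$ to a state bisimilar to $x$ has length exactly $m$. So the states $J^mx$ are pairwise non-bisimilar, and $Ix$ is not regular.

Thus $Ix$ is regular exactly when Player 0 wins. The construction takes polynomial time, so regularity of BPA is EXPTIME-hard. This completes the proof of Theorem C. ∎
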